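\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\jj}{\mathfrak j}
\newcommand{\K}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\bB}{\mathbf B}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\rk}{\operatorname{rank}}

\begin{document}

\title{Bounding the entries of a minimal free resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

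\begin{abstract}
We show that a graded module over a standard graded commutative algebra has a minimal free resolution whose matrices have entries of bounded degree, provided that the module has finite projective dimension on the punctured spectrum. This covers the residue field, for which Eisenbud, Reeves and Totaro raised the question in 1994. It also covers all modules of finite length, and all modules over the coordinate ring of a smooth projective variety. For the residue field we give explicit bounds.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Over a singular graded ring most minimal free resolutions are infinite. The ranks and degrees of their free modules have been studied at length (see \cite{Av} and \cite{MP}), but much less is known about their matrices. In 1994 Eisenbud, Reeves and Totaro \cite[Section 4]{ERT} bounded the degrees of syzygies over a ring defined by monomials. They observed that the resulting bound on the entries of the $n$th matrix grows linearly with $n$, and they asked whether there is a minimal resolution, of the residue field for instance, in which all the entries have low degree. The question makes sense for any finitely generated graded module $M$ over any standard graded commutative algebra $R$.

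\begin{defn}
The module $M$ has {\it bounded entries} if the free modules in its minimal resolution have homogeneous bases for which the entries of all the matrices have degree at most $w$, for a single integer $w$.
\end{defn}

When $R$ is Artinian there is nothing to prove. When $R$ is Koszul every module has finite regularity \cite{AE}, so its resolution is nearly pure and any bases will do. For hypersurfaces and Golod rings, good bases can be read off from the structure theorems in \cite{Ei} and \cite{Bu}. In general the degrees of the free modules are of no help. Over $k[x,y,z]/(x^2,y^3)$, for example, the $2n$th module in the resolution of $k$ has generators in every degree from $2n$ to $3n$, and a poor choice of basis produces entries of degree $n+1$.

Cassidy and Shelton \cite{CS} showed how to work without purity. They call an algebra $\K_2$ if its Yoneda algebra is generated in cohomological degrees 1 and 2. They prove that this depends on just two low-degree pieces of the resolution of $k$: the linear part of each matrix, and the {\it essential} part of the product of two consecutive lifted matrices \cite[Theorem 4.4]{CS}. Their criterion ignores the rest of the matrices. The goal of this paper is to bound the whole of each matrix, removing terms of high degree by a change of basis. The rings need not be $\K_2$.

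\begin{thm}\label{main}
Let $R$ be a standard graded commutative algebra over any field, with irrelevant ideal $\m$, and let $M$ be a finitely generated graded $R$-module. If $M_\p$ has finite projective dimension over $R_\p$ for every prime $\p\ne\m$, then $M$ has bounded entries.
\end{thm}

In particular the question of \cite{ERT} has a positive answer for the residue field, and for every module when $\operatorname{Proj}R$ is smooth. The closest earlier work is that of Eisenbud and Huneke \cite{EH}, which was motivated by the same question. For modules that are locally free of constant rank on the punctured spectrum, they proved that the syzygies satisfy an Artin--Rees lemma with a uniform exponent. Aberbach, Hosry and Striuli \cite{AHS} removed the hypothesis on the module. Those theorems limit how deep a minimal syzygy can lie in the $\m$-adic filtration, but they do not limit its terms of highest degree. Theorem \ref{main} also answers, for this class of modules, a question of Brown, Dao and Sridhar \cite{BDS} on ideals of minors (Corollary \ref{minors}).

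Section 3 treats the residue field, where the inessential terms can be removed directly. There we obtain explicit bounds, including one for $\K_2$ algebras and a multigraded one for the monomial rings of \cite{ERT}. For other modules we start in Section 4 from Iyengar's bar resolution \cite{Iy}. It is generated by finitely many matrices but is not minimal. The difficulty is that cancelling its unit entries can raise degrees without bound (Example \ref{bidiagonal}). Sections 5, 6 and 7 show how to avoid this for a single matrix of arbitrary size, and Section 8 proves Theorem \ref{main}. The use of annihilators of $\Ext$ follows \cite{EH}. Our bookkeeping with matrices of bounded width is borrowed from controlled algebra \cite{PW}, and the sums over chains in Section 6 are those of algebraic Morse theory \cite{Sk}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Notation}

Let $k$ be a field and $S=k[z_1,\dots,z_e]$ a standard graded polynomial ring, $e\ge1$, with irrelevant ideal $\n$. Throughout, $R=S/I$ for a homogeneous ideal $I\subset\n^2$, and $\m=\n/I$. We refer to the images of the $z_i$ as the {\it variables}. As in \cite{CS}, an element of $I$ is {\it essential} if it is nonzero in $I/\n I$. All $R$-modules are graded and finitely generated. Maps between them are homogeneous, and have degree $0$ unless we say otherwise.

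A {\it based} module is a free module with a chosen homogeneous basis. If $D:P\to Q$ is a map of based modules, then $D_{qp}$ is the coefficient of the basis element $q$ in $D(p)$. We say that this entry {\it leads from} $\deg p$ {\it to} $\deg q$.

\begin{defn}
The map $D$ has {\it width at most $w$} if $D_{qp}=0$ whenever $|\deg p-\deg q|>w$.
\end{defn}

A map of degree $0$ never leads upward, and its width is the largest degree of an entry. The width of a composite is at most the sum of the widths.

An {\it interval} is a set of consecutive integers, and its {\it length} is its cardinality. For an interval $J$ we write $P^J$ for the span of the basis elements with degree in $J$, and $\pi_J$ for the projection onto $P^J$. The symbols $P^{>J}$, $P^{\le s}$, $\pi_{<J}$, $\pi_{>s}$ and so on have the obvious meanings. We put $D_J=\pi_JD\pi_J$. An entry {\it leads across} $J$ if it leads from above $J$ to below $J$.

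%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Essential parts and the residue field}

In this section $R$ carries either its standard grading or, if $I$ is generated by monomials, its $\mathbb N^e$-grading. Multidegrees are compared coordinatewise.

Let $(K,d)$ be the Koszul complex of $R$ on the variables. By a theorem of Gulliksen and Schoeller (see \cite[Theorem 6.3.5]{Av}), the minimal resolution $(F,\partial)$ of $k$ is obtained from $K$ by adjoining exterior and divided power variables of homological degree at least 2. Thus $F$ is a differential graded $K$-module, and $F=K\otimes_kV$ for a graded vector space $V$ with $V_0=k$ and $V_1=0$. We write
$$\partial=d+\mu_0+\mu_1+\dots+\mu_e,$$
where $\mu_p$ is $K$-linear, with the usual sign rule, and maps $V$ into $K_p\otimes V$. So $\mu_p$ is a matrix over $K_p$, and we call its entries {\it coefficients}. The graded commutator $[d,\mu_p]$ is obtained by applying $d$ to the coefficients. The equation $\partial^2=0$ says that
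\begin{equation}\label{MC}
[d,\mu_p]=-\sum_{i+j=p-1}\mu_i\mu_j .
\end{equation}

\begin{thm}\label{residue}
Let $b_0=0,b_1,\dots,b_e$ be real numbers, or real vectors in the multigraded case, such that $b_i+b_j\le b_{i+j+1}$ and $H_p(K)$ is concentrated in degrees $\le b_p$. Then $V$ can be chosen so that, for every $p$, the coefficients of $\mu_p$ have degree $\le b_p$.
\end{thm}

\begin{proof}
Suppose that the conclusion holds for all $\mu_i$ with $i<p$. Let $\mu'$ be the part of $\mu_p$ formed by the coefficients whose degree is not $\le b_p$. The coefficients on the right side of \eqref{MC} have degree $\le b_p$, and $d$ preserves degrees. So the coefficients of $\mu'$ are cycles, and by hypothesis they are boundaries.

Write $\mu'=[d,\gamma]$, where $\gamma$ is a $K$-linear endomorphism of $F$ that preserves homological and internal degrees and has coefficients in $K_{p+1}$. Since $\gamma$ is nilpotent, we may replace $V$ by $(1+\gamma)^{-1}V$. This replaces $\partial$ by $(1+\gamma)\partial(1+\gamma)^{-1}$, which equals $\partial-\mu'$ up to terms with coefficients in $K_{>p}$. The matrices $\mu_i$ with $i<p$ are unchanged, and $\mu_p$ now satisfies the bound.
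\end{proof}

\begin{rmk}
After this change of basis $\mu_0=0$, so the coefficients of $\mu_1$ are cycles. Lift $\partial$ to $S$. Under the isomorphism $H_1(K)\cong I/\n I$, the class of $\mu_1$ is the block from $V$ to $V$ in the essential part of the square of this lift. The higher $\mu_p$ play the same role for $H_p(K)$.
\end{rmk}

\begin{cor}\label{explicit}
The minimal resolution of $k$ has homogeneous bases with the following properties.
\begin{enumerate}
\item Let $\lambda\ge1$ be such that $\Tor^S_p(R,k)$ vanishes in degrees above $\lambda(p+1)$ for all $p$. Then all entries have degree at most $\lambda(e+1)-e$.
\item If $R$ is $\K_2$ and $I$ is generated in degrees at most $N$, where $N\ge2$, then all entries have degree at most $(N-1)e$.
\item If $I$ is generated by monomials with least common multiple $f$, then the bases can be taken multihomogeneous, with every entry a scalar multiple of a variable or of a divisor of $f^{\lfloor(e+1)/2\rfloor}$.
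\end{enumerate}
\end{cor}

\begin{proof}
Use the $R$-basis of $F$ given by products of the standard basis of $K$ with a basis of $V$. The entries contributed by $d$ are variables, up to sign. A coefficient of $\mu_p$ of degree $j$ contributes entries of degree $j-p$. Recall that $H_p(K)=\Tor^S_p(R,k)$.

For (1), take $b_p=\lambda(p+1)$ when $p\ge1$. For (3), the Taylor resolution shows that $H_p(K)$ lives in multidegrees $\le\deg f$, so we may take $b_p=\lfloor(p+1)/2\rfloor\deg f$.

For (2) it suffices to show that $b_p=Np$ is allowed (compare \cite{ACI}). Since $\Ext_R(k,k)$ is generated by $\Ext^1$ and $\Ext^2$, the space $V_j$ lives in degrees at most $Nj/2$. Filtering $F$ by the homological degree of $V$ gives a spectral sequence from $H(K)\otimes V$ to $k$. For $p>0$, the space $H_p(K)\otimes V_0$ must be killed by differentials from subquotients of $H_i(K)\otimes V_j$ with $i+j=p+1$ and $j\ge2$. By induction these live in degrees at most $Ni+Nj/2\le Np$.
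\end{proof}

\begin{example}
For $R=k[z]/(z^N)$, the bounds in (1) and (2) both equal $N-1$. This is the degree of every second matrix in the resolution of $k$.
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A resolution generated in low degrees}

The minimal resolution of a general module is not free over $K$, so the argument above does not apply to it. In this section we give up minimality and construct a resolution whose differentials and homotopies all come from finitely many matrices.

Let $\cA$ be a differential graded $S$-algebra that is a finite graded free resolution of $R$, with $\cA_0=S$ and $\cA_i=0$ for $i>e$. One obtains $\cA$ from a Tate resolution by factoring out the boundaries in homological degree $e$ and everything above them. The last term is free by the syzygy theorem.

Suppose that $\cN$ is a differential graded $\cA$-module that is a finite $S$-free resolution of an $R$-module. By a theorem of Iyengar \cite{Iy} (see also \cite[Section 3.1]{Av}), the bar construction
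$$\bB(\cN)=\bigoplus_{p\ge0}R\otimes_S(\Sigma\cA_{\ge1})^{\otimes p}\otimes_S\cN$$
is an $R$-free resolution of the same module, with terms of finite rank. We give it the tensor product basis. Its differential is a signed sum of the differentials of the factors, the products of adjacent factors, and the action of the last $\cA_{\ge1}$ on $\cN$. These operations are given by finitely many matrices over $S$, so the entries of $\bB(\cN)$ have bounded degree.

An $\cA$-linear map $\varphi$, of any homological degree, induces a map $\bB(\varphi)=1\otimes\varphi$. Its entries are those of $\varphi$ up to sign. This construction respects composition and commutators with the differentials.

\begin{prop}\label{bar}
Suppose that $M_\p$ is free for all $\p\ne\m$. Then there are positive integers $w$ and $c$, a based free resolution $(G,\partial)$ of $M$, and for each variable $z$ maps $h:G_n\to G_{n+1}$ of degree $c$, such that
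\begin{enumerate}
\item $\partial h+h\partial=z^c$ on $G_n$ for all $n\ge1$, and
\item all the maps $\partial$ and $h$ have width at most $w$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $g:F_0\to M$ be a free cover. The module $\Ext^1_R(M,\ker g)$ has finite length, so it is killed by $\m^c$ for some $c\ge1$. Hence for each variable $z$ there is a map $f:M\to F_0$ of degree $c$ with $gf=z^c$.

Let $\cF$ be the free $\cA$-module on a basis of $F_0$. Let $\cG$ be a semifree resolution of $M$ over $\cA$ with finitely generated terms. Lift $f$ and $g$ to $\cA$-linear chain maps $f:\cG\to\cF$ and $g:\cF\to\cG$. Both $z^c$ and $gf$ lift multiplication by $z^c$, so $z^c-gf=\partial s+s\partial$ for an $\cA$-linear homotopy $s$.

The acyclic submodule $\cG_{>e+1}+\partial\cG_{e+2}$ is preserved by $s$. It is killed by $f$, because $\cF$ vanishes above homological degree $e$. After factoring it out, we may assume that $\cG$ is a finite $S$-free resolution of $M$. Put $G=\bB(\cG)$.

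The standard contraction $\kappa$ of $\bB(\cF)$ moves the last copy of $\cA$ inside the bar. It has entries $0$ and $\pm1$, and $\partial\kappa+\kappa\partial=1$ in positive homological degrees. Therefore $h=\bB(s)+\bB(g)\kappa\bB(f)$ satisfies (1). The entries of $h$ have bounded degree and $h$ has degree $c$, which gives (2).
\end{proof}

\begin{rmk}\label{Taylor}
Eisenbud, Reeves and Totaro also ask whether, for a monomial ideal $I$, there is a resolution of $k$, not necessarily minimal, whose entries are proper divisors of the least common multiple $f$ of the generators. Assume that every variable divides $f$. In the bar construction, take for $\cA$ the Taylor resolution of $R$ with its usual product (its length may exceed $e$, which does not matter here). Take for $\cN$ the Taylor complex on the generators of $I$ together with the variables. All the structure constants divide $f$, and $f=0$ in $R$, so $\bB(\cN)$ is such a resolution.
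\end{rmk}

Bounded entries do not automatically survive the passage to a minimal complex.

\begin{example}\label{bidiagonal}
Over $k[z]$, let $P$ have basis $p_1,\dots,p_n$ and let $Q$ have basis $q_0,\dots,q_{n-1}$, with degrees given by the subscripts. Define $D(p_i)=zq_{i-1}-q_i$, where $q_n=0$. Then $D$ has width 1, but cancelling its unit entries leaves the matrix $(z^n)$.
\end{example}

The homotopies in Proposition \ref{bar} will rule out this behavior.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Matrix lemmas}

This section collects three facts about matrices over a domain $A$ of dimension $\delta$ that is a quotient of a polynomial ring over $k$. Let $A_{\le m}$ be the image of the polynomials of degree at most $m$. We write $\rk_\q$ for the rank of a matrix over the residue field of a prime $\q$, and $\rk_0$ for its generic rank. It is important that none of the constants depends on the size of the matrices.

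\begin{lemma}\label{factor}
Let $\theta$ be a matrix over $A_{\le m}$ with $\rk_0\theta=\rho$. Then $\theta=\theta'\theta''$, where $\theta'$ is a matrix over $A_{\le m}$ and $\theta''$ is a matrix over $k$ with at most $\rho\dim_kA_{\le m}$ rows.
\end{lemma}

\begin{proof}
Choose $\rho$ rows that span the row space of $\theta$ over the fraction field. The constant vectors killed by these rows form a subspace of codimension at most $\rho\dim_kA_{\le m}$, and $\theta$ kills this subspace. Take for $\theta''$ the quotient map.
\end{proof}

The next lemma is a partial converse. Its proof uses two known results.

The first is Hermann's bound \cite{He}. If polynomials $f_i$ of degree at most $m$ generate the unit ideal, then $1=\sum g_if_i$ with the degrees of the $g_i$ bounded in terms of $m$ and the number of variables.

The second is a case of the basic element theorem \cite[Theorem A]{EE}. If a matrix over a Noetherian ring of dimension $\delta$ has rank greater than $\delta$ at every prime, then its image contains a vector whose entries generate the unit ideal.

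\begin{lemma}\label{units}
For every $m$ there are positive integers $C$ and $m'$ with the following property. If $\theta$ is a matrix over $A_{\le m}$ and $\rk_\q\theta\ge(\delta+1)\rho$ for all primes $\q$, where $\rho$ is a nonnegative integer, then there are matrices $\psi$ and $\phi$ over $A_{\le m'}$ such that $\psi\theta\phi$ is an identity matrix of size at least $\rho/C$.
\end{lemma}

\begin{proof}
We first find $m'$ such that, when $\rho=1$, there are a row $\psi$ and a column $\phi$ over $A_{\le m'}$ with $\psi\theta\phi=1$.

Suppose that $k$ is infinite. At each $\bar k$-point of $\operatorname{Spec}A$, the kernel of $\theta$ has codimension greater than $\delta$. These kernels therefore lie in a proper subvariety of the space of constant vectors, and we choose $\phi$ over $k$ outside it. The entries of $\theta\phi$ lie in $A_{\le m}$ and generate the unit ideal. Hermann's bound, applied to them together with the relations of $A$, provides $\psi$.

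Suppose that $k$ is finite. The minors of $\theta$ of size $\delta+1$ generate the unit ideal and lie in the finite dimensional space $A_{\le(\delta+1)m}$. So a bounded number of them generate the unit ideal, and we may replace $\theta$ by a submatrix of bounded size. There are only finitely many such matrices. The basic element theorem provides $\phi$ and $\psi$ for each one.

Now let $\rho\ge1$ be arbitrary, and put $C=2\dim_kA_{\le m+m'}$. Choose $\psi_1$ and $\phi_1$ as above. The constant columns $v$ with $\psi_1\theta v=0$ form a subspace of codimension at most $C/2$. So do the constant rows $u$ with $u\theta\phi_1=0$. Restricting $\theta$ to these two subspaces gives a new matrix over $A_{\le m}$, whose rank at each prime has dropped by at most $C$. Choose $\psi_2$ and $\phi_2$ for the new matrix, and continue. By construction $\psi_i\theta\phi_j=0$ for $i\ne j$. After $j$ steps the rank still exceeds $\delta$ everywhere, as long as $jC\le\rho-1$. We thus obtain at least $\rho/C$ pairs.
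\end{proof}

In the last lemma, $P$ and $Q$ are free $A$-modules of finite rank whose basis elements are labeled by integers, and we use the notation of Section 2.

\begin{lemma}\label{ranks}
Let $\Theta:P\to Q$ be a map that never leads upward. Suppose that $\Theta H\Theta=\Theta$ for a map $H$ of width at most $w$. Then for every prime $\q$ and all $a,b$ with $a+w\le b-w$,
$$\rk_\q\Theta_{(a,b]}\ \ge\ \rk_0\Theta_{(a+w,\,b-w]} .$$
\end{lemma}

\begin{proof}
Working over the residue field of $\q$, put
$$r_\q(s)=\dim\Theta(P^{\le s}),\qquad y_\q(s)=\dim\big(\Theta(P)\cap Q^{\le s}\big).$$
An element $v$ of the image of $\Theta$ satisfies $v=\Theta Hv$, so $r_\q(s)\le y_\q(s)\le r_\q(s+w)$.

Ranks can only drop under specialization, so $r_\q\le r_0$. The rank of $\Theta$ equals that of the idempotent $\Theta H$, and so is independent of $\q$. Since $y_\q(s)=\rk_\q\Theta-\rk_\q(\pi_{>s}\Theta)$, we get $y_\q\ge y_0$. It follows that
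$$r_\q(b)\ge y_\q(b-w)\ge y_0(b-w)\ge r_0(b-w),\qquad y_\q(a)\le r_0(a+w).$$
Finally $\Theta_{(a,b]}=\pi_{>a}\Theta\pi_{\le b}$, and therefore
$$\rk_\q\Theta_{(a,b]}\ge r_\q(b)-y_\q(a)\ge r_0(b-w)-r_0(a+w)\ge\rk_0\Theta_{(a+w,\,b-w]}.\qedhere$$
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cancelling units I, the affine case}

Fix positive integers $w$ and $c$ for this section and the next. A map $D:P\to Q$ of based $R$-modules is {\it pivoted} if $D\otimes k$ sends some of the basis elements of $P$ to distinct basis elements of $Q$, and sends the others to zero. We call the former {\it pivots}, and identify each with its partner in $Q$. Every map becomes pivoted after a change of bases over $k$.

\begin{defn}
A pivoted map $D$ is {\it admissible} if it has width at most $w$ and, for each variable $z$, there is a map $H:Q\to P$ of degree $c$ and width at most $w$ with $DHD=z^cD$.
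\end{defn}

Let $D$ be pivoted and let $J$ be an interval. The square submatrix of $D$ on the pivots with degree in $J$ is the identity modulo $\m$. Let $W_J:Q\to P$ be its inverse, extended by zero, and put
$$D[J]=D-DW_JD=(1-DW_J)D=D(1-W_JD).$$
This is the matrix left by cancelling the pivots in $J$. Its rows and columns at those pivots are zero. Expanding $W_J$ as a geometric series shows that, when $p$ and $q$ are not pivots in $J$,
\begin{equation}\label{chains}
D[J]_{qp}=\sum(-1)^j\,D_{qu_j}D_{u_ju_{j-1}}\cdots D_{u_1p}.
\end{equation}
The sum runs over $j\ge0$ and all chains $u_1,\dots,u_j$ of pivots in $J$ with strictly decreasing degrees. The entries of $W_J$, $W_JD$ and $DW_J$ are given by similar sums.

Our aim is to remove the entries of $D[J]$ that lead across $J$. In this section we do so after passing to a domain and inverting a variable. Let $\p$ be a homogeneous prime of $R$, let $z$ be a variable not in $\p$, and put $A=R/(\p,z-1)$. Then $A$ is a domain, $A_{\le m}$ is the image of $R_m$, and $(R/\p)[z^{-1}]=A[z,z^{-1}]$.

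\begin{prop}\label{affine}
There are integers $L_0$ and $m\ge1$ with the following property. For every admissible $D$ and every interval $J$ of length $L_0$, there are matrices $X:P^{>J}\to P^J$ and $Y:Q^J\to Q^{<J}$ over $A_{\le m}$ such that
$$(\pi_{<J}+Y)\,D[J]\,(\pi_{>J}+X)=0\quad\text{over }A .$$
\end{prop}

\begin{proof}
Let $\delta=\dim A$, $\ell=5w$ and $C_1=\dim_kA_{\le\ell}$. Let $C$ be the constant that Lemma \ref{units} provides for matrices over $A_{\le(\delta+3)\ell}$. Put $\nu=CC_1$ and $L_0=(2\nu(\delta+3)+1)\ell$.

We work over $A$, and write $W=W_J$ and $\Theta=D[J]$. Call a matrix {\it small} if its entries lie in $A_{\le m}$ for some $m$ that is independent of $D$ and $J$. Sums and products of a bounded number of small matrices are small. The matrices $D$, $H$, $W$ and $\Theta$ are small. By homogeneity, $\Theta_\Delta$ has entries in $A_{\le n}$ for any interval $\Delta$ of length $n$. From $DHD=D$ and $\Theta W=0$ we get
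$$\Theta H\Theta=(1-DW)D(1-WD)=\Theta .$$

Divide $J$ into consecutive {\it windows} of length $\ell$. Choose a window $\Delta=(a,a+5w]$ for which $\rho=\rk_0\Theta_\Delta$ is least. At least $\nu(\delta+3)$ windows lie on one side of $\Delta$. Transposing all matrices and negating all degrees preserves both the hypotheses and the conclusion, so we may assume that these windows lie below $\Delta$.

\smallskip
{\it Step 1: the entries from above $J$ to below $\Delta$ can be made to factor through $\Theta_\Delta$.} Put
$$\chi=\pi_{\le a+4w},\quad \chi'=\pi_{>a+w},\quad \sigma=(1-WD)\pi_{>J},\quad \omega=\pi_{\le a}(1-DW).$$
Then $D\sigma=\Theta\pi_{>J}$ and $\omega D=\pi_{\le a}\Theta$. The image of $\chi\sigma$ lies in the span of the pivots in $J$, so $\omega D\chi\sigma=0$. Dually $\omega\chi'D\sigma=0$. The bound on the width of $D$ gives $(1-\chi')D(1-\chi)=0$, that is, $\chi'D\chi=\chi'D+D\chi-D$. Hence
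\begin{equation}\label{cut}
-\pi_{\le a}\Theta\pi_{>J}=-\omega D\sigma=\omega\chi'D\chi\sigma=(\omega\chi'D)\,H\,(D\chi\sigma).
\end{equation}
Since $D$ never leads upward, we have
\begin{align*}
D\chi\sigma&=\chi\Theta\pi_{>J}+\epsilon, &\epsilon&=-\chi D(1-\chi)\sigma,\\
\omega\chi'D&=\pi_{\le a}\Theta\chi'+\epsilon', &\epsilon'&=-\omega(1-\chi')D\chi'.
\end{align*}
The image of $\epsilon$ lies in degrees $(a+3w,a+4w]$, and $\epsilon'$ vanishes on the basis elements with degree outside $(a+w,a+2w]$. So $\epsilon'H\epsilon=0$.

Put $X_1=\chi'HD\chi\sigma$ and $Y_1=\epsilon'H\chi$. These matrices are small, and $X_1=\pi_\Delta X_1$ and $Y_1=\pi_{\le a}Y_1\pi_\Delta$. Equation \eqref{cut} now reads
$$-\pi_{\le a}\Theta\pi_{>J}=\pi_{\le a}\Theta X_1+Y_1\Theta\pi_{>J}.$$
With $\Omega=\pi_{\le a}+Y_1$, it follows that $\Omega\Theta(\pi_{>J}+X_1)=Y_1\Theta_\Delta X_1$. By Lemma \ref{factor}, padding with zeros if necessary,
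\begin{equation}\label{lowrank}
\Omega\,\Theta\,(\pi_{>J}+X_1)=lg
\end{equation}
for small matrices $g:P^{>J}\to A^r$ and $l:A^r\to Q^{\le a}$, where $r=C_1\rho$.

\smallskip
{\it Step 2: an identity matrix of size $r$ factors through the part of $\Theta$ below $\Delta$.} From the windows below $\Delta$ form $\nu$ disjoint intervals $\Gamma_1,\dots,\Gamma_\nu$, each made of $\delta+3$ consecutive windows. On the inner $\delta+1$ windows of $\Gamma_i$, the matrix $\Theta$ is block triangular, and each diagonal block has generic rank at least $\rho$. Lemma \ref{ranks} then gives $\rk_\q\Theta_{\Gamma_i}\ge(\delta+1)\rho$ for all $\q$. By Lemma \ref{units} there are small $\psi_i$ and $\phi_i$ such that $\psi_i\Theta_{\Gamma_i}\phi_i$ is an identity matrix of size at least $\rho/C$.

The block matrix $(\psi_i\Theta\phi_j)$ is triangular with $\nu$ identity blocks on its diagonal, so it has a small inverse. Its size is at least $\nu\rho/C=r$. We conclude that there are small matrices $\phi$ and $\psi$, which involve only basis elements in $J$ of degree at most $a$, with $\psi\Theta\phi=1_r$.

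\smallskip
{\it Step 3.} The image of $\Theta\phi$ lies in degrees at most $a$, so $\Omega\Theta\phi=\Theta\phi$. Put
$$X=X_1+\phi(1-\psi l)g,\qquad l'=l+\Theta\phi(1-\psi l).$$
By \eqref{lowrank} we have $\Omega\Theta(\pi_{>J}+X)=l'g$. Moreover $\psi l'=1_r$, so $(1-l'\psi)l'=0$ and
$$\pi_{<J}(1-l'\psi)\,\Omega\,\Theta\,(\pi_{>J}+X)=0 .$$
Finally $\pi_{<J}(1-l'\psi)\Omega=\pi_{<J}+Y$, where $Y=\pi_{<J}(Y_1-l'\psi-l'\psi Y_1)$ satisfies $Y=Y\pi_J$. Both $X$ and $Y$ are small.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Cancelling units II, the graded case}

We now return to $R$. The denominators in Proposition \ref{affine} will be cleared by Noetherian induction.

For a pivoted map $D$, let $\jj(D,J)$ be the ideal generated by the entries of $\pi_{<J}D[J]\pi_{>J}$. A {\it move on $J$} replaces $D$ by $\beta D\alpha$, where $\alpha$ and $\beta$ are automorphisms that are the identity modulo $\m$ and satisfy $\alpha-1=(\alpha-1)_J$ and $\beta-1=(\beta-1)_J$. A move does not change the pivots, and moves on disjoint intervals commute.

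\begin{lemma}\label{jumps}
Let $D$ be pivoted.
\begin{enumerate}
\item If $J\subset J'$, then every entry of $D[J']$, $W_{J'}$, $W_{J'}D$ or $DW_{J'}$ that leads across $J$ lies in $\jj(D,J)$. In particular $\jj(D,J')\subset\jj(D,J)$.
\item Let $J_1$ and $J_2$ be subintervals of $J'$, with $J_1$ above $J_2$. If no nonzero entry of $D$ leads from in or above $J_1$ to in or below $J_2$, then $\jj(D,J')\subset\jj(D,J_1)\,\jj(D,J_2)$.
\item A move on an interval disjoint from $J$ does not change $\jj(D,J)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each entry in (1) is a signed sum over chains, as in \eqref{chains}. Count the two ends of a chain among its members, and cut the chain at its last member $p$ above $J$ and its first member $q$ below $J$. With the outer parts fixed, the middle parts sum to $D[J]_{qp}$. This proves (1).

In (2), the first member of a contributing chain below $J_1$ still lies above $J_2$. So the middle parts for $J_1$ and for $J_2$ do not overlap, and they can be summed independently.

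A move as in (3) does not change $W_J$. It multiplies $\pi_{<J}D[J]\pi_{>J}$ on one side by an invertible matrix.
\end{proof}

\begin{defn}
A homogeneous ideal $\mathfrak a$ of $R$ is {\it attainable} if there is an $L\ge1$ such that, for every admissible $D$ and every interval $J$ of length $L$, some move on $J$ turns $D$ into a map $D'$ with $\jj(D',J)\subset\mathfrak a$.
\end{defn}

\begin{prop}\label{zero}
The zero ideal is attainable.
\end{prop}

\begin{proof}
The ideal $\m$ is attainable for degree reasons, and so is every ideal that contains an attainable one. The product of two attainable ideals is also attainable. Indeed, perform the two moves on intervals separated by a gap of length $w$. No nonzero entry of the result leads across the gap, so parts (2) and (3) of Lemma \ref{jumps} apply.

Suppose that $0$ is not attainable, and let $\p$ be maximal among the homogeneous ideals that are not. By the remarks above, $\p$ is prime and $\p\ne\m$. Choose a variable $z\notin\p$, and let $L_0$ and $m$ be as in Proposition \ref{affine}. The ideal $\p+(z^m)$ is attainable, say with length $L_1$. We will show that $\p$ is attainable with length $L_0+2L_1+4w$.

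Divide an interval $J$ of this length, from top to bottom, into intervals
$$J^+,\ J_1,\ T,\ J_0,\ B,\ J_2,\ J^-\qquad\text{of lengths}\qquad w,\ L_1,\ w,\ L_0,\ w,\ L_1,\ w .$$
Let $\hat J$ be the union of the middle five. Given an admissible $D$, perform moves on $J_1$ and $J_2$ to obtain a map $\tilde D$ for which $\jj(\tilde D,J_1)$ and $\jj(\tilde D,J_2)$ lie in $\p+(z^m)$. The map $\tilde D$ agrees with $D$ on $T\cup J_0\cup B$. It has no nonzero entry that leads across $J^+$, $T$, $B$ or $J^-$.

Let $W$ be the matrix $W_{\hat J}$ for $\tilde D$, and put
$$\Phi=-\pi_TW\tilde D\pi_{>\hat J},\qquad \Psi=-\pi_{<\hat J}\tilde DW\pi_B .$$
By Lemma \ref{jumps}(1), the entries of $\Phi$ and $\Psi$ lie in $\p+(z^m)$. Also $\Phi=\Phi\pi_{J^+}$ and $\Psi=\pi_{J^-}\Psi$.

Let $\pi_*$ be the projection onto the basis elements in $J_0$ that are not pivots. Consider a chain that contributes to $\tilde D[\hat J]$. If it starts above $\hat J$ and ends in or below $J_0$, its last member above $J_0$ is a pivot in $T$. If it starts in or above $J_0$ and ends below $\hat J$, its first member below $J_0$ is a pivot in $B$. Cutting at these members gives
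\begin{equation}\label{sandwich}
(\pi_{<\hat J}+\pi_*)\,\tilde D[\hat J]\,(\pi_{>\hat J}+\pi_*)=(\Psi+\pi_*)\,D[J_0]\,(\Phi+\pi_*).
\end{equation}

Let $X$ and $Y$ be the matrices that Proposition \ref{affine} provides for $D$ and $J_0$. Since $D[J_0]$ has zero rows and columns at the pivots in $J_0$, we may assume that $X=\pi_*X$ and $Y=Y\pi_*$. Regard $X$ and $Y$ as maps of degree $0$ over $A[z,z^{-1}]$. They lead downward and have entries in $A_{\le m}$, so $z^mX$ and $z^mY$ have entries in $R/\p$. Hence $X\Phi$ and $\Psi Y$ have entries in $R/\p$. Lift them to homogeneous matrices $\hat X$ and $\hat Y$ over $R$, lifting zero entries to zero. By \eqref{sandwich},
$$(\pi_{<\hat J}+\hat Y)\,\tilde D[\hat J]\,(\pi_{>\hat J}+\hat X)=\Psi\,(\pi_{<J_0}+Y)\,D[J_0]\,(\pi_{>J_0}+X)\,\Phi=0$$
over $(R/\p)[z^{-1}]$. Since $R/\p$ is a domain, the left side has entries in $\p$.

The automorphisms $\alpha=1+\hat X$ and $\beta=1+\hat Y$ define a move on $J$. This move does not change the submatrix on the pivots in $\hat J$, and $\alpha W=W=W\beta$. Therefore $(\beta\tilde D\alpha)[\hat J]=\beta\,\tilde D[\hat J]\,\alpha$, and so $\jj(\beta\tilde D\alpha,\hat J)\subset\p$. By Lemma \ref{jumps}(1), $\jj(\beta\tilde D\alpha,J)\subset\p$. Thus $\p$ is attainable, which is a contradiction.
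\end{proof}

\begin{thm}\label{cancel}
There is an integer $w'$, depending only on $R$, $w$ and $c$, with the following property. For every admissible $D:P\to Q$ there are automorphisms $\alpha$ of $P$ and $\beta$ of $Q$ such that $\alpha^{\pm1}$ and $\beta^{\pm1}$ have width at most $w'$ and
$$\beta D\alpha=\begin{pmatrix}1&0\\0&\theta\end{pmatrix},$$
where the entries of $\theta$ lie in $\m$.
\end{thm}

\begin{proof}
Let $L$ be a length with which $0$ is attainable. Partition $\mathbb Z$ into intervals of length $L$. For each of them choose a move as in Proposition \ref{zero}, and perform all these moves together. The automorphisms used, and their inverses, have width less than $L$. By Lemma \ref{jumps}(3), the resulting map $D'$ has $\jj(D',J)=0$ for every interval $J$ of the partition.

Write $D'$ in blocks, with the pivots first, and let $U$ be the block on the pivots. By Lemma \ref{jumps}(1), no nonzero entry of $U^{-1}$ leads across an interval of the partition. So $U^{-1}$ has width at most $2L$. Now
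$$\begin{pmatrix}U^{-1}&0\\-D_{21}U^{-1}&1\end{pmatrix}
\begin{pmatrix}U&D_{12}\\D_{21}&D_{22}\end{pmatrix}
\begin{pmatrix}1&-U^{-1}D_{12}\\0&1\end{pmatrix}
=\begin{pmatrix}1&0\\0&D_{22}-D_{21}U^{-1}D_{12}\end{pmatrix}.$$
The two outer matrices on the left, and their inverses, have width at most $w+4L$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Minimal resolutions with bounded entries}

Applying Theorem \ref{cancel} to one differential after another would enlarge the width at every step. We avoid this by treating all the even differentials at once, and then all the odd ones.

\begin{proof}[Proof of Theorem \ref{main}]
For $\p\ne\m$ the projective dimension of $M_\p$ is at most $e$. Finitely many matrices do not affect the conclusion, so we may replace $M$ by its $e$th syzygy and assume that $M_\p$ is free for all $\p\ne\m$. Take $G$, $w$, $c$ and the homotopies $h$ from Proposition \ref{bar}. For $n\ge1$ the identity $\partial h+h\partial=z^c$ on $G_n$ gives $\partial_nh\partial_n=z^c\partial_n$. So each $\partial_n$ is admissible after a change of bases over $k$, and such a change does not affect widths.

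The pairs $(G_n,G_{n-1})$ with $n$ even are disjoint, so we can apply Theorem \ref{cancel} to all the even differentials simultaneously. In the new bases, every differential and every homotopy has width at most $w+2w'$, and each even differential has the form $1\oplus\theta$. Since $\partial^2=0$, the identity blocks split off: $G$ is the direct sum of a contractible complex and a resolution $G'$ of $M$, each spanned by part of the basis. The even differentials of $G'$ have entries in $\m$. The submatrices of the homotopies on $G'$ still satisfy condition (1) of Proposition \ref{bar}.

Repeat the argument for the odd differentials of $G'$, with $w+2w'$ in place of $w$. The even differentials keep their entries in $\m$. The result is a minimal resolution of $M$ whose differentials have bounded width, as required.
\end{proof}

\begin{cor}
Every $R$-module of finite length has bounded entries. If $\operatorname{Proj}R$ is regular, for instance if $R$ is the coordinate ring of a smooth projective variety in any embedding, then every $R$-module has bounded entries.
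\end{cor}

\begin{proof}
In the first case $M_\p=0$ for $\p\ne\m$. In the second case $R_\p$ is regular for $\p\ne\m$.
\end{proof}

Let $I_r(\partial_n)$ be the ideal of $r\times r$ minors of the $n$th matrix in the minimal resolution of $M$. Brown, Dao and Sridhar \cite[Section 2]{BDS} ask whether the descending chain of ideals $\sum_{n\ge j}I_r(\partial_n)$ must stabilize as $j$ grows. They prove that it does over complete intersections and Golod rings, and for $r=1$ over isolated singularities.

\begin{cor}\label{minors}
Let $M$ be as in Theorem \ref{main}. Then there is a $w$ such that $I_r(\partial_n)$ is generated in degrees at most $rw$ for all $r$ and $n$. For every $r$, the chain of ideals $\sum_{n\ge j}I_r(\partial_n)$ stabilizes.
\end{cor}

\begin{proof}
The first statement follows from Theorem \ref{main}. It shows that each ideal in the chain is generated by its intersection with the finite dimensional space $R_{\le rw}$.
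\end{proof}

\begin{rmk}
We note the limits of these results. Theorem \ref{main} makes no assertion about modules of infinite projective dimension at a prime other than $\m$. In contrast with Corollary \ref{explicit}, its proof gives no explicit bound, and its bases are homogeneous only for the standard grading. Finally, for a monomial ideal $I$, Eisenbud, Reeves and Totaro ask for more than Remark \ref{Taylor} provides, namely a resolution whose entries are proper divisors of the individual generators of $I$. We have not settled that finer question.
\end{rmk}

\end{document}
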